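\documentclass[twocolumn,amsmath,amssymb,aps,secnumarabic,nofootinbib]{revtex4}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Step}[1]{\smallskip\noindent\emph{Step #1.}}

\begin{document}
\title{Nearly linear designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a compact, connected, semisimple Lie group acts transitively on a
space $X$. We prove that every invariant $M$-dimensional space of functions on
$X$ is integrated exactly by an equal-weight formula with $O(M\log\log M)$
points, with an absolute constant. Kane proved the bound $M(M-1)$ and
conjectured $O(M)$, so we miss his conjecture by the factor $\log\log M$. For an
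arbitrary compact connected Lie group the bound is $O(M\log\log(M\kappa))$,
where $\kappa$ is the ratio of the extreme Casimir eigenvalues.

The points are products of random group elements at geometrically decreasing
scales. We fix one factor at a time by vector balancing, and we cancel each
rounding error exactly by biasing points that have not yet been fixed.
\end{abstract}

\maketitle

\section{Introduction}

The average of a trigonometric polynomial of degree $n$ over the circle equals
its average over the vertices of a regular $(n+1)$-gon. Thus a number of points
proportional to the number of functions suffices, even though all of the
weights are equal. It is natural to ask whether this is due to symmetry alone.

Let a compact connected Lie group $G$ act transitively on $X$, and let $V$ be a
$G$-invariant space of continuous real functions on $X$ with mean zero, of
dimension $0<M<\infty$. A \emph{design} of size $N$ is a list of points
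$x_1,\ldots,x_N$, not necessarily distinct, such that
$$f(x_1)+f(x_2)+\cdots+f(x_N)=0$$
for every $f\in V$. Designs exist by a theorem of Seymour and Zaslavsky
\cite{SZ}. Kane \cite{Kane} showed that there is one of size at most $M(M-1)$,
and he conjectured that $O(M)$ points suffice. For the polynomials of degree at
most $t$ on a sphere of fixed dimension, a linear bound is the theorem of
Bondarenko, Radchenko, and Viazovska \cite{BRV}. We will prove the conjecture up
to an iterated logarithm for all semisimple groups.

\begin{theorem} There is an absolute constant $C$ such that, if $G$ is
semisimple, then $V$ has a design of every size
$$N\ge CM\log\log(8M).$$
\label{th:main} \end{theorem}

This covers spheres of dimension at least 2, Grassmannians of dimension at
least 2, and flag manifolds, uniformly in the dimension and with any choice of
harmonics. For example, let $V$ consist of the harmonics on $S^2$ of degrees
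$1,2,4,\ldots,2^j$, so that $M$ is about $2^{j+2}$. The bounds in \cite{Kane}
and \cite{BRV} are then both of order $4^j$, while Theorem~\ref{th:main} gives
$O(2^j\log j)$.

Semisimplicity is used only to limit the range of frequencies in $V$. Replace
$G$ by its image in the orthogonal group of $V$, and choose an invariant inner
product on its Lie algebra $\g$. If $\xi$ is a standard Gaussian element of
$\g$, then the Casimir operator $\Lambda=-\E\,\xi^2$ is positive definite on
$V$. Let $\kappa$ be the ratio of its largest eigenvalue to its smallest.

\begin{theorem} There is an absolute constant $C$ such that, for any compact
connected Lie group $G$, the space $V$ has a design of every size
$$N\ge CM\log\log(8M\kappa).$$
\label{th:general} \end{theorem}

The difficulty is that $V$ may contain many widely different frequencies. A
motion of the points that corrects the low frequencies scrambles the high ones.
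We avoid it by keeping the points random for as long as possible, with expected
sum exactly zero throughout. Most of them belong to small clusters whose
expected sums depend linearly on an adjustable parameter. Whenever we fix some
of the random choices, we cancel the error by adjusting clusters that are still
untouched. Fixing a cluster causes an error of second order, while adjusting it
has an effect of first order. So each use of a cluster doubles the number of
correct digits, and this is the source of the iterated logarithm.

The choices are made by vector balancing. We need both the Koml\'os conjecture,
proved by Guo, Fang, and Lu \cite{GFL}, and a one-sided form of the theorem of
Marcus, Spielman, and Srivastava \cite{MSS}. Since we need them for the same
signs, we derive them together from a lemma of Karingula and Lovett \cite{KL}.

\section{The proof}

Give $H=V$ its $L^2$ inner product and identify each point of $X$ with the
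vector that represents evaluation there. Then $X$ is an orbit $Gw\subset H$, and
$$\int_G gw\,dg=0\qquad \int_G (gw)(gw)^T dg=1.$$
A design is a list of points of the orbit with sum zero. We first dispose of
the relation between the two theorems.

\begin{lemma} If $G$ is semisimple, then $\kappa\le M^6$ for the
Hilbert-Schmidt inner product on $\g$. Thus Theorem~\ref{th:general} implies
Theorem~\ref{th:main}. \end{lemma}

\begin{proof} We have $\|\Lambda\|\le\tr\Lambda=\dim\g\le M^2$. On an
irreducible summand $H'$, the operator $\Lambda$ is a scalar $\lambda$, and
$$\lambda\dim H'\ge\|Y|_{H'}\|_{HS}^2/\|Y\|_{HS}^2$$
for every non-zero $Y\in\g$. Take $Y$ to be $i$ times a coroot that acts
non-trivially on $H'$. By the representation theory of $\mathfrak{sl}_2$, the
eigenvalues of $Y/i$ on $H$ are integers of absolute value less than $M$. The
right side is then at least $M^{-3}$, so $\lambda\ge M^{-4}$.
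\end{proof}

From now on $C$ and $c$ are positive absolute constants that may change from
line to line. The next lemma and its proof are those of \cite{KL}, with
densities in place of finite distributions.

\begin{lemma} Let $p$ be a probability density of bounded support on
$\R^D\times Y$, where $Y$ is a finite subset of a Euclidean space. If
$v_1,\ldots,v_n\in\R^D$ satisfy $\|p(\cdot+6v_i)-p\|_1\le\frac23$, then there
are signs $\eps_i$ such that
$$\operatorname{mean}(p)+\sum_i\eps_i(v_i,0)\in\operatorname{conv}\{p>0\}.$$
\label{l:split} \end{lemma}

\begin{proof} The case $n=0$ is clear. Otherwise let $v=3v_n$ and define a
density on $\R^D\times Y\times\{0,1\}$ by
\begin{align*}
p'(x,y,0)&=\tfrac12\max\{p(x+v,y),p(x-v,y)\}\\
p'(x,y,1)&=\tfrac12\min\{p(x+v,y),p(x-v,y)\}.
\end{align*}
Its mean is $(\operatorname{mean}(p),b)$ with $b\ge\frac13$. Sorting a pair of
numbers is an $\ell^1$ contraction, so $p'$ satisfies the hypothesis for
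$v_1,\ldots,v_{n-1}$. Take the signs and the convex combination given by
induction. Each of its points with last coordinate 0 can be moved into
$\{p>0\}$ by one of $\pm v$. The other points have total weight $b$ and can be
moved by either one. So we can add $tv$ for every $t$ in a closed subinterval of
$[-1,1]$ of length $2b$. This interval contains $\frac13$ or $-\frac13$.
\end{proof}

\begin{lemma} (a) Let $a_i$ be vectors with $|a_i|\le1$. Let $b_i$ be vectors
and $\Gamma$ a positive definite matrix with
$$\sum_i b_ib_i^T\preceq\Gamma\qquad \ip{b_i}{\Gamma^{-1}b_i}\le\delta^2,$$
where $0<\delta\le c$. Then there are signs with
$$\Bigl\|\sum_i\eps_ia_i\Bigr\|_\infty\le C\qquad
  \sum_i\eps_ib_ib_i^T\succeq-C\delta\Gamma.$$

(b) If $Z_i$ are compact sets of Euclidean diameter at most 1 and
$p_i\in\operatorname{conv}Z_i$, then there are $z_i\in Z_i$ with
$\|\sum_i(z_i-p_i)\|_\infty\le C$.
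\label{l:signs} \end{lemma}

\begin{proof} Let $r$ be a large constant. For $s\in(-r,r)^n$ put
$$\phi_i=r^2-s_i^2\qquad Z=\delta\Gamma+\sum_is_ib_ib_i^T.$$
Let $p$ be the density proportional to $(\det Z)^4\prod_i\phi_i^2$ where
$Z\succ0$, and zero elsewhere. Write $Y=Z^{-1}$ and $y_i=\ip{b_i}{Yb_i}$, and for
a fixed vector $v$ write $F_i=\ip{v}{Yb_i}^2$. Then
$$\partial_i\log p=4y_i-4s_i/\phi_i\qquad \partial_iF_i=-2y_iF_i.$$
The function $\phi_iF_ip$ is continuously differentiable with compact support,
since $(\det Z)^2F_i$ is a polynomial. Integrating its $i$th derivative gives
$$6\,\E[s_iF_i]=2\,\E[\phi_iy_iF_i]\ge0.$$
We sum over $i$ and then apply the Cauchy-Schwarz inequality:
$$\E\ip{v}{Yv}\ge\delta\,\E\ip{Yv}{\Gamma Yv}
  \ge\frac{\delta\,(\E\ip{v}{Yv})^2}{\ip{v}{\Gamma^{-1}v}}.$$
With $v=b_i$, this says that $\E y_i\le\delta$. Integrating the derivatives of
$\phi_ip$ and $s_ip$ now yields
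$$0\le\E s_i\le r^2\delta\qquad \E[s_i^2/\phi_i]\le\tfrac14+r\delta.$$
Since $r|s_i|/\phi_i\le1+s_i^2/\phi_i$, we conclude that
$\|\partial_ip\|_1\le5/r+8\delta$.

On the space containing the $a_i$, take the product density proportional to
$\prod_j(r^2-x_j^2)_+^2$. Its logarithmic derivatives are independent, with
mean zero and variance $C/r^2$. So its derivative along $a_i$ has $L^1$ norm at
most $C/r$. If $r$ is large and $\delta$ is small, Lemma~\ref{l:split} applies
to the product of the two densities and the vectors $(a_i,e_i)$. The set where
this product is positive is convex, so
$$\Bigl\|\sum_i\eps_ia_i\Bigr\|_\infty<r\qquad
  \delta\Gamma+\sum_i(\E s_i+\eps_i)b_ib_i^T\succ0.$$
This proves (a).

Part (b) is the usual binary rounding argument \cite{LSV}. By approximation,
assume that each $p_i$ is the average of a list of $2^j$ elements of $Z_i$. Pair
off each list, apply (a) to the differences, and keep one element of each pair.
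The sum of the averages moves by at most $C2^{-j}$ in each coordinate. Now
repeat.
\end{proof}

We next set up the scales. Normalize $\Lambda$ so that its least eigenvalue is
4, and write
$$H=H_1\oplus\cdots\oplus H_k\qquad k\le1+\log_4\kappa,$$
where the \emph{block} $H_\sigma$ belongs to the eigenvalues in
$[4^\sigma,4^{\sigma+1})$. We write $v_\sigma$ for the component of $v$ in
$H_\sigma$ and $\|\cdot\|_\sigma$ for the operator norm there. Blocks equal to
zero are ignored, and a function of $\sigma$ is regarded as an operator on $H$.
Put
$$m_\sigma=\dim H_\sigma=|w_\sigma|^2\qquad m(J)=\sum_{\sigma\in J}m_\sigma.$$
When $m(J)>0$, we have the $G$-invariant seminorm
$$\|v\|_J^2=\frac1{m(J)}\sum_{\sigma\in J}4^{-\sigma}|v_\sigma|^2.$$

Let $K$ be a large absolute constant, to be chosen last; $C$ and $c$ do not
depend on it. Let $P=C\sqrt{\log2M}$, with the constant required in
Lemma~\ref{l:digits}. Let $B$ be the least power of 2 with $2^B\ge P$, and let
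$T=2^L$ be the least power of 2 above $K(k+\log2M)$. Then
$$q=B+L=O(\log\log(8M\kappa)).$$
For $1\le s\le T$, let $\ell(s)$ be the larger of $B$ and the greatest power of
2 that divides $s$. Let $s^+$ be the least multiple of $8\ell(s)$ greater than
$s$, and let
$$J_s=(s-128\ell(s),\,s].$$
By treating each value of $\ell(s)$ separately, we see that each integer lies
in at most $Cq$ of the intervals $J_s$, and in at most $Cq$ of the intervals
$[s,s^+)$.

\begin{lemma} For each integer $u$ there is a symmetric, compactly supported
random element $\eta_u\in\g$ such that
\begin{align}
\E|(e^{\eta_u}-1)v_\sigma|^2&\ge c\min(1,4^{\sigma-u})|v_\sigma|^2\label{e:move}\\
\|\E e^{\eta_u}\|_\sigma&\le1-c\min(1,4^{\sigma-u})\label{e:gap}\\
\|1-\E e^{\eta_u}\|_\sigma&\le4^{\sigma-u-1},\label{e:near}
\end{align}
and such that always
\begin{align}
\|\eta_u\|_\sigma&\le P2^{\sigma-u}\label{e:op}\\
\|\eta_uw\|_J&\le C(1+|s-u|)2^{-u}\label{e:semi}
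\end{align}
for all $s$ and for $J=J_s$ or $J=\{s\}$. Given $y\in H$ and numbers
$\beta_\sigma\ge0$, we can also require that
\begin{equation}
\sum_\sigma\beta_\sigma|\eta_uy_\sigma|^2
 \le C\sum_\sigma\beta_\sigma4^{\sigma-u}|y_\sigma|^2.\label{e:extra}
\end{equation}
\label{l:digits} \end{lemma}

\begin{proof} Let $v\in H_\sigma$ be a unit vector. Choose the Gaussian $\xi$,
and then choose $\nu$ from the spectral measure of $\sqrt{-\xi^2}$ at $v$. Then
$\E\nu^2\ge4^\sigma$. By Wick's formula and the Cauchy-Schwarz inequality,
$\E\nu^4=\E|\xi^2v|^2\le3\cdot16^{\sigma+1}$. The Paley-Zygmund inequality shows
that $\nu\ge2^{\sigma-1}$ with probability at least $2p_0$, for an absolute
$p_0>0$.

Let $\eta_u=2^{-u-2}t\xi$, where $t$ is uniform on $[-1,1]$ and $\xi$ is
conditioned on a closed event of probability at least $1-p_0$. The operator
$\E e^{\eta_u}$ is symmetric, and
$$\ip{v}{\E e^{\eta_u}v}=\E\,\frac{\sin(2^{-u-2}\nu)}{2^{-u-2}\nu}.$$
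This gives \eqref{e:move}--\eqref{e:near}, whatever the event, because
$$c\min(1,x^2)\le1-\frac{\sin x}x\le\min\bigl(\tfrac54,\tfrac16x^2\bigr).$$

It remains to choose the event. The tail bound for matrix Gaussian series
\cite{Tropp} says that
$$\Pr[\|\xi\|_\sigma\ge x]\le2m_\sigma e^{-x^2/(2\|\Lambda\|_\sigma)}.$$
So we can impose \eqref{e:op} for all $\sigma$ at a cost of $p_0/3$ in
probability. Since $\E\|\xi w\|_J^2\le4$ and $\sum_s(1+|s-u|)^{-2}\le C$,
Markov's inequality lets us impose \eqref{e:semi} at the same cost, and likewise
\eqref{e:extra}.
\end{proof}

We call $\eta_u$ a \emph{digit}. Let
$$Q_u=\E e^{\eta_u}\,\E e^{\eta_{u+1}}\cdots\E e^{\eta_k},$$
with $Q_u=1$ for $u>k$. By \eqref{e:gap} and \eqref{e:near}, there is an
absolute $0<\gamma\le\frac18$ such that
\begin{equation}\begin{aligned}
\|Q_u-1\|_\sigma&\le\tfrac12&&(\sigma\le u)\\
\|Q_u\|_\sigma&\le8^{-\gamma(\sigma-u)}&&(\sigma\ge u).
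\end{aligned}\label{e:Q}\end{equation}

\begin{lemma} Let $A$ be a bounded random element of the algebra spanned by $G$,
and let $g\in G$ be independent and Haar random. If $\E A^TA\succeq\varphi$ for a
function $\varphi(\sigma)\ge0$, then $\E(gAw)(gAw)^T\succeq\varphi$.
\label{l:average} \end{lemma}

\begin{proof} The operator $\Psi(A)=\int(gAw)(gAw)^Tdg$ commutes with $G$. So it
is determined by the numbers
$$\tr(R\Psi(A))=\ip{w}{A^TARw}$$
for $R$ commuting with $G$, and it is a linear function of $A^TA$. The algebra
contains $\Lambda$, and hence $\sqrt\varphi$ and $A'=(\E A^TA-\varphi)^{1/2}$.
Thus $\E\Psi(A)=\Psi(\sqrt\varphi)+\Psi(A')\succeq\varphi$.
\end{proof}

We can now define the clusters, which we call \emph{units}. A unit is a random
list of points of $X$. It depends on some fixed \emph{data} and on a \emph{tilt}
$\theta\in[0,1]$, and its expected sum has the form
$$y+(\theta-\tfrac12)d.$$
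We call $d$ its \emph{slope}. There are two kinds.

A \emph{plain unit} for an interval $I=(a,b]$ has data $(g,\zeta)$, where $g$ is
Haar random and $\zeta$ is a copy of $\eta_a$. It is the single point
$$ge^{t\zeta}e^{\eta_b}e^{\eta_{b+1}}\cdots e^{\eta_k}w,$$
where $t=1$ with probability $\theta$ and otherwise $t=0$. Its slope is
$d=g(e^\zeta-1)Q_bw$.

A \emph{balanced unit} with parameters $a\le s$ has data $(g,\eta,\zeta)$. Here
$g$ is Haar random and $\eta$ is a copy of $\eta_s$. Given $\eta$, the element
$\zeta$ is a copy of $\eta_a$ that satisfies \eqref{e:extra} for the vector
$(e^\eta-1)Q_sw$, with $\beta_\sigma=4^{a+s-2\sigma}$ on $J_s$ and zero
elsewhere. Let $U$ be uniform on $[0,1]$ and put
$$t_1=\lfloor U+\theta\rfloor\qquad t_2=U+\theta-t_1\qquad t_3=-U.$$
This is a constant-sum coupling, of the kind studied in \cite{GR}. The sum of the
$t_i$ is always $\theta$, while $t_1$ is Bernoulli with mean $\theta$ and the
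laws of $t_2$ and $t_3$ do not depend on $\theta$. With $g_+=ge^\zeta$ and
$g_-=g$, the unit consists of the twelve points
$$g_\epsilon\,e^{\epsilon t_i\eta}
 \prod_{s\le u<s^+}e^{\epsilon'\eta_u}\prod_{u\ge s^+}e^{\epsilon\eta_u}\,w,$$
for $\epsilon,\epsilon'=\pm$ and $i=1,2,3$. The products are in increasing order
and stop at $u=k$, and the twelve points share the same independent digits. The
slope is
\begin{align}
d&=2g\bigl[e^\zeta(e^\eta-1)+(e^{-\eta}-1)\bigr]Q_sw\label{e:d1}\\
 &=2g\bigl[(e^\zeta-1)(e^\eta-1)+(e^\eta+e^{-\eta}-2)\bigr]Q_sw.\label{e:d2}
\end{align}

We will \emph{release} a unit by fixing $t$ or $(t_1,t_2,t_3)$, and then fix its
digits in increasing order. At each of these choices, a \emph{jump} is the
difference between two possible values of the conditional expected sum.

Say that $z\in H$ has \emph{type} $(a,u)$ if, for all $\sigma$ and $s$,
\begin{align}
|z_\sigma|&\le C8^{-\gamma|\sigma-u|}\sqrt{m_\sigma}\label{e:z1}\\
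\|z\|_{J_s}&\le C(1+|s-u|)2^{-u}\label{e:z2}\\
|z_\sigma|&\le CP^22^{2\sigma-a-u}\sqrt{m_\sigma}.\label{e:z3}
\end{align}

\begin{lemma} For a plain unit, the jumps at digit $u$ satisfy \eqref{e:z1}, and
\begin{equation}|d_\sigma|\le C8^{-\gamma\dist(\sigma,I)}\sqrt{m_\sigma}.
\label{e:plain}\end{equation}
For a balanced unit, the slope has type $(a,s)$ and the jumps at release have
type $(s,s)$. The jumps at digit $u$ have type $(s,u)$ if $u<s^+$, and type
$(a,u)$ otherwise.

On average over the data, $\E dd^T\succeq c1_I$ for a plain unit, and
$$\E dd^T\succeq c\min(1,4^{\sigma-a})\,4^{\sigma-s}\,1_{\sigma\le s}$$
for a balanced unit.
\label{l:units} \end{lemma}

\begin{proof} For an invariant seminorm,
$\|(hh'-1)w\|\le\|(h-1)w\|+\|(h'-1)w\|$. So by \eqref{e:semi}, the factors of
index $u$ or more move a point by at most $C(1+|s-u|)2^{-u}$ in the seminorms for
$J_s$ and $\{s\}$. This gives \eqref{e:z2}, and it gives \eqref{e:z1} for
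$\sigma\le u$. For $\sigma>u$, equation \eqref{e:z1} follows from \eqref{e:Q}.
The same argument gives \eqref{e:plain}.

For \eqref{e:z3}, expand to first order using \eqref{e:op}. The case of the slope
is clear from \eqref{e:d2}. At release, the first-order terms depend only on
$t_1+t_2+t_3=\theta$. At a digit $u<s^+$, pair the points that differ only in
$\epsilon'$. They receive opposite digits, and the products of their earlier
factors differ by at most $CP2^{\sigma-s}$ on $H_\sigma$. So the first-order
terms add up to at most $CP^22^{2\sigma-s-u}\sqrt{m_\sigma}$, and the same bound
holds for the remainders. At a later digit, pair the points that differ only in
$\epsilon$, whose earlier products differ by at most $CP2^{\sigma-a}$.

For the last claims we use Lemma~\ref{l:average}. The plain case follows from
\eqref{e:move} and \eqref{e:Q}. In the balanced case, take $v\in H_\sigma$ with
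$\sigma\le s$ and let $v_\pm=(e^{\pm\eta}-1)Q_sv$. These have equal length, so
by \eqref{e:gap},
$$\E_\zeta|e^\zeta v_++v_-|^2\ge c\min(1,4^{\sigma-a})|v_+|^2.$$
Finally $\E|v_+|^2\ge c4^{\sigma-s}|v|^2$, and we apply \eqref{e:d1}.
\end{proof}

The units are organized into sets called \emph{reserves}. Each reserve $F$ has a
\emph{mass} and two functions of $\sigma$, its \emph{capacity} $c_F$ and its
\emph{tolerance} $W_F$. Reserves of mass zero are omitted.

For each $1\le s\le T$ there is a \emph{long} reserve of balanced units with
$a=s-64\ell(s)$. It has mass $m(J_s)$, and
\begin{align*}
c_s&=Km(J_s)\min(1,4^{\sigma-a})\,4^{\sigma-s}\,1_{J_s}\\
W_s&=\sum_{s'=s}^T16^{-\gamma(s'-s)}c_{s'}.
\end{align*}
For each $1\le\tau\le k$ there is a \emph{short} reserve of balanced units with
$a=s=\tau$. It has mass $m_\tau$, and
\begin{align*}
c'_\tau&=Km_\tau1_{\{\tau\}}\\
\frac1{W'_\tau}&=\frac{16^{\gamma|\sigma-\tau|}}{Km_\sigma}
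  +\sum_{s=\sigma}^\tau\frac{2^{\tau-s}}{W_s}.
\end{align*}
For each dyadic interval $I\subseteq(0,T]$ of length $2^j\ge1$ there is a
\emph{wide} reserve of plain units. It has mass $m(I)$, and
$$c_I=Km(I)1_I\qquad W_I=16^{-\gamma\dist(\sigma,I)}c^{(j)},$$
where $c^{(j)}$ is the sum of $c_{I'}$ over the dyadic intervals of length
$2^j$. The \emph{top} reserve is the one with $I=(0,T]$.

\begin{lemma} (a) Let $z$ have type $(a,u)$, where $u\ge s-1$ and
$a\ge s-32\ell(s)$. Then
$$\sum_{\sigma\le s}\frac{|z_\sigma|^2}{W_s(\sigma)}\le\frac{C3^{s-u}}K.$$
(b) Every slope of a reserve $F$ satisfies $\ip{d}{W_F^{-1}d}\le C/K$.
\label{l:small} \end{lemma}

\begin{proof} Write $D=s-\sigma$. If $0\le D<64\ell(s)$, then
$W_s\ge Km(J_s)4^{\sigma-s}$. By \eqref{e:z2}, these blocks contribute at most
$C(1+|s-u|)^24^{s-u}/K$.

Now let $D\ge64\ell(s)$, which forces $s<T$. We will use only that
$a-\sigma\ge D/2$. Since $P\le2^B$, equation \eqref{e:z3} gives
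$$|z_\sigma|^2\le C2^{-D/2}4^{\sigma-u}m_\sigma.$$
Choose a power of 2 in $[D/32,D/16)$, and let $s'\le T$ be its first multiple
greater than $s$. Then $s'-s<D/16$ and $s'-\sigma<64\ell(s')$, so
$$W_s(\sigma)\ge16^{-\gamma(s'-s)}Km_\sigma4^{\sigma-s'}
  \ge2^{-D/4}Km_\sigma4^{\sigma-s}.$$
Thus the block contributes at most $C2^{-D/4}4^{s-u}/K$. This proves (a).

In (b), the wide case follows from \eqref{e:plain}, by summing over each dyadic
interval in turn. The short case follows from \eqref{e:z1} and (a). In the long
case, use \eqref{e:z1} for $\sigma>s$, where
$W_s\ge16^{-\gamma(\sigma-s)}Km_\sigma$. The two estimates in (a) apply when
$D<64\ell(s)$ and when $D\ge128\ell(s)$. In the remaining range,
$$W_s\ge Km(J_s)4^{2\sigma-a-s}.$$
The first term of \eqref{e:d2} then contributes at most $C/K$ by \eqref{e:extra},
because $(e^\eta-1)Q_sw$ satisfies \eqref{e:z2} with $u=s$. So does the second
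term, whose length in $H_\sigma$ is at most
$2P^24^{\sigma-s}\sqrt{m_\sigma}\le2\cdot2^{2\sigma-a-s}\sqrt{m_\sigma}$.
\end{proof}

Each unit of a short reserve or of the top reserve will be used in $q$
independent copies with the same data. Every other unit is used once. Let $q_i$
be the number of copies of unit $i$.

Let $\omega$ be the gauge function of $\operatorname{conv}X$. It is finite,
since $X$ spans $H$ and has mean zero. It is sublinear, and $\omega(v)\le N$
means that $v$ is the expected sum of $N$ suitably distributed points of $X$.

\begin{lemma} We can choose finitely many units for each reserve so that
\begin{equation}
\sum_{i\in F}d_id_i^T\succeq\tfrac34c_F-CK^{-1/2}W_F\label{e:gram}
\end{equation}
for every $F$, and
$$\sum_iq_i\le CKqM\qquad \omega\Bigl(-\sum_iq_iy_i\Bigr)\le CKqM.$$
\label{l:select} \end{lemma}

\begin{proof} We halve a large sample repeatedly, as in \cite{NOU}. By
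Lemma~\ref{l:units}, $n_F\E dd^T\succeq c_F$ for an integer $n_F$ at most $CK$
times the mass of $F$. The sum $n$ of the numbers $n_F$, counting copies, is at
most $CKqM$. For a very large $r$, sample $2^rn_F$ units for each $F$. Define
$$\Gamma_r=\bigoplus_F\Bigl(W_F+2^{-r}\sum_{i\in F}d_id_i^T\Bigr)$$
and $S_r=2^{-r}\sum_iq_iy_i$. By the law of large numbers, we can assume that
$$\Gamma_r\succeq(1-K^{-1/2})\bigoplus_F(W_F+c_F)\qquad\omega(-S_r)\le1.$$

Let $\delta=C(2^rK)^{-1/2}$. We claim that we can pass from $r$ to $r-1$,
keeping only some of the units, so that
\begin{align*}
\Gamma_{r-1}&\succeq(1-C\delta)\Gamma_r\\
\omega(-S_{r-1})&\le(1+C\delta)\,\omega(-S_r)+C\delta n,
\end{align*}
and so that $2^{-r}\sum q_i$ increases by at most $C2^{-r}q$. The values of
$\delta$ have sum $CK^{-1/2}$, so the lemma follows when we reach $r=0$.

The top reserve has $W_F=c_F=KM$, so by induction it has
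$\sum d_ld_l^T\succeq2^rKM/2$. Hence there is a linear map $\Theta$ with
$v=\sum_l(\Theta v)_ld_l$ for all $v$, summed over the top reserve, and
$|\Theta y_i|\le\delta$ for all $i$. Apply Lemma~\ref{l:signs}(a) with
$\Gamma=\Gamma_r$ and
$$a_i=\frac{q_i}{2q}\,(1,\Theta y_i/\delta)\qquad b_i=2^{-r/2}d_i,$$
where $b_i$ is placed in the summand of its reserve. The hypothesis holds by
Lemma~\ref{l:small}(b). Keep the units with sign $+$. The claims about $\Gamma$
and the count are immediate. Moreover
$$e=S_{r-1}-S_r=2^{-r}q\sum_l\theta_ld_l\qquad|\theta_l|\le\delta'=C\delta.$$
In the top reserve, $y_l\pm d_l/2\in X$. So $2\delta'S_r-e$ is a non-negative
combination of points of $X$ with total weight at most $C\delta n$. The claim
about $\omega$ follows from
$$-S_{r-1}=-(1+2\delta')S_r+(2\delta'S_r-e).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:general}] Let $N\ge CKqM$. Take all
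copies of the units from Lemma~\ref{l:select}, with every tilt equal to
$\frac12$. By the bound on $\omega$, we can add independent \emph{free} points,
making $N$ points in all, so that the expected sum is zero.

The rest of the proof has four steps. In the first we describe a rounding
operation that keeps the expected sum equal to zero. In the second we use it to
fix the free points and the plain units. In the third we fix all of the
balanced units except those of the last long reserve, and in the fourth we fix
those.

\Step{1} Suppose that we have weights $\alpha_F\ge0$, supported on unreleased
reserves, with
\begin{equation}
\sum_F\alpha_F^2W_F\le C\,\Gamma\qquad
\Gamma=\sum_F\alpha_F^2c_F>0.\label{e:dom}
\end{equation}
Suppose also that we wish to make one choice in each of some other units or free
points, and that all of the jumps satisfy
\begin{equation}\ip{z}{\Gamma^{-1}z}\le C/K.\label{e:jump}\end{equation}
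If $K$ is large, then by \eqref{e:gram},
$$A=\sum_F\alpha_F^2\sum_{i\in F}d_id_i^T\succeq\Gamma/2.$$
Define $(\Phi z)_i=\alpha_F\ip{d_i}{A^{-1}z}$ for $i\in F$. Then
$$z=\sum_F\sum_{i\in F}\alpha_F(\Phi z)_id_i\qquad
  |\Phi z|^2\le2\ip{z}{\Gamma^{-1}z}.$$
By Lemma~\ref{l:signs}(b), we can make all of the choices so that the total
change $z$ in the expected sum has $\|\Phi z\|_\infty\le CK^{-1/2}$. We cancel it
exactly by subtracting $\alpha_F(\Phi z)_i/q_i$ from the tilt of each copy of
unit $i$. We call this a \emph{rounding}. It changes each tilt by at most
\begin{equation}C\alpha_FK^{-1/2}/q_i.\label{e:tilt}\end{equation}

We will mostly use the following weights, which depend on integers $1\le f\le T$
and $u\ge f-1$. Give the long reserve $s\ge f$ and the short reserve $\tau\ge f$
the weights
$$\alpha_s=2^{-\gamma|u-f|-\gamma(s-f)}\qquad\alpha'_\tau=2^{-\gamma|\tau-u|}.$$
We call the result an \emph{$(f,u)$-rounding}. Here
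\begin{equation}\begin{aligned}
\Gamma&\ge4^{-\gamma|u-f|}W_f\\
\Gamma&\ge4^{-\gamma|\sigma-u|}Km_\sigma\qquad(\sigma\ge f).
\end{aligned}\label{e:gamma}\end{equation}
The long reserves satisfy \eqref{e:dom} by a geometric sum. So do the short
ones: when $\sigma\ge f$ use $W'_\tau\le16^{-\gamma|\sigma-\tau|}Km_\sigma$, and
when $\sigma<f$ use $W'_\tau\le2^{f-\tau}W_f$. By \eqref{e:gamma},
\eqref{e:z1}, and Lemma~\ref{l:small}(a), condition \eqref{e:jump} holds for
jumps of type $(a,u)$ with
\begin{equation}a\ge f-32\ell(f).\label{e:ok}\end{equation}
When $f=1$, it follows from \eqref{e:z1} alone.

\Step{2} First fix the free points, with weight 1 on the top reserve. The jumps
have length at most $2\sqrt M$, and $\Gamma=KM$.

Then for $j=L,\ldots,1$, release all of the wide reserves of length $2^j$ at
once, with weight 1 on those of length $2^{j-1}$. The jumps are the slopes, up to
sign, and $\Gamma=c^{(j-1)}$. Condition \eqref{e:dom} is a geometric sum, and
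\eqref{e:jump} follows from \eqref{e:plain}. Release the wide reserves of length
1 in the same way, with weight 1 on the short reserves.

Finally for $u=1,\ldots,k$, fix digit $u$ in all plain units that have it, by a
$(1,u)$-rounding.

\Step{3} For $s=1,\ldots,T-1$ in turn, we do two things.

First, consider the units already released whose first unfixed digit is $s$. For
each $u\le k$ in $[s,s^+)$, in order, fix digit $u$ in all of them by an
$(s,u)$-rounding. To see that this is allowed, let such a unit have been treated
at the times $s_1<\cdots<s_n=s$, where $s_{i+1}=s_i^+$ and $n\ge2$. Then
$$s_{i+1}-s_i\le8\ell(s_i)\le\ell(s_{i+1}).$$
So $s-s_1\le2\ell(s)$, and the parameter $a$ of the unit satisfies
$$a\ge s_1-64\ell(s_1)\ge s-10\ell(s).$$
Thus \eqref{e:ok} holds.

Second, release the long and short reserves with index $s$ by an
$(s+1,s)$-rounding. Then fix each of their digits $u\le k$ in $[s,s^+)$ by an
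$(s+1,u)$-rounding. These jumps have type $(s,u)$, so \eqref{e:ok} holds again.

We must check that the tilts stay in range. A wide reserve is adjusted only once.
For each pair $(f,u)$ there are at most four $(f,u)$-roundings, so the weights
that a long reserve receives have sum at most $C$. For each $u$ there are at most
$Cq$ roundings, because $u$ lies in at most $Cq$ intervals $[s,s^+)$. So the
weights that a short reserve receives have sum at most $Cq$, and its units have
$q$ copies. By \eqref{e:tilt}, every tilt stays in $[\frac14,\frac34]$ if $K$ is
large.

\Step{4} Only the long reserve $T$ is still random. Its units have no digits,
since $T>k$. Let $\theta_i$ be their tilts. Replace unit $i$ by the twelve points
with $(t_1,t_2,t_3)=(x_i,0,0)$, where $x_i\in[0,1]$. The sum of these points
agrees to first order in $\eta$ with the expected sum at tilt $x_i$. Hence the
sum of all $N$ points is
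$$\sum_i(x_i-\theta_i)d_i+R(x),$$
where $R$ is continuous and, by \eqref{e:op},
$$|R(x)|\le CKqM^{3/2}P^24^{k-T}.$$
Since $W_T=c_T\ge KM4^{-T}$, equation \eqref{e:gram} gives a linear map $\Theta$
with $v=\sum_i(\Theta v)_id_i$ and norm at most $C2^TM^{-1/2}$. Thus
$$|\Theta R(x)|\le CKqMP^24^k2^{-T}\le\tfrac14,$$
by the choice of $T$, if $K$ is large. The map $x\mapsto\theta-\Theta R(x)$ sends
the unit cube to itself, so it has a fixed point by Brouwer's theorem. At that
point the $N$ points sum to zero.
\end{proof}

\section{Final remarks}

The factor $q$ enters the count three times. Each block belongs to $L+1$ wide
reserves and to $O(q)$ long reserves, and each short reserve is copied $q$ times.
In each case the cause is that a unit can be released only once. Afterwards its
position at finer scales is dictated by rounding, and we no longer know that
\eqref{e:gram} would hold for its later motions. A linear bound by this method
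would require a way to maintain such an inequality through many roundings.

Lemma~\ref{l:signs}(a) may be useful elsewhere. Its matrix half can be made
two-sided by using a second copy of the determinant density, shifted in the
opposite direction. Determinants serve as barriers in \cite{MSS} and in the work
of Akbas and Sra on matrix discrepancy \cite{AS}. Other recent proofs of the
Kadison-Singer theorem use potential functions along a walk \cite{EJ,Kathuria}.

Finally, Kane singles out the case of the circle. For distinct positive integers
$n_1,\ldots,n_M\le n$, Theorem~\ref{th:general} provides $O(M\log\log 16n)$
complex numbers of modulus 1 with
$$\sum_jz_j^{n_i}=0\qquad(1\le i\le M).$$
The dependence on $n$ is very weak, but our argument does not remove it. Nor does
it remove the factor $\log\log M$ from Theorem~\ref{th:main}, although we expect,
with Kane, that the true bound is linear.

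\end{document}
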